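\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\sm}{\mathsf{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\wt}{wt}
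\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Groups of class two, PORC functions, and points on varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f(n,p)$ denote the number of groups of order $p^n$ with nilpotency class at most two; these are the groups of order $p^n$ whose irreducible characters are all Heisenberg. Higman and Evseev showed that large portions of this count are polynomial on residue classes (PORC) as functions of $p$. We prove that $f(n,p)$ itself is not PORC for any sufficiently large $n$, and that it does not become polynomial when the primes are sorted by their Frobenius classes in a number field. In fact, the number of $\FF_p$-points of an arbitrary scheme of finite type over $\ZZ$ can be recovered, for large $p$, by rounding a fixed linear combination of the numbers $f(n,p)$ whose coefficients are PORC functions divided by a power of $p$.
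\end{abstract}

\section{Introduction}

Let $f(n,p)$ denote the number of isomorphism classes of groups of order $p^n$ with nilpotency class at most two. This article concerns the way this number varies with the prime $p$ when $n$ is held fixed.

Counting problems for finite $p$-groups which are intractable in general often have polynomial answers in class two. The unitriangular group $\mathbf{U}_n(\FF_q)$ is a good illustration. Call an irreducible character of a group $G$ \emph{Heisenberg} if its kernel contains $[G,[G,G]]$. No usable description of all irreducible characters of $\mathbf{U}_n(\FF_q)$ is known, yet Marberg \cite{M} matched the Heisenberg characters with labeled lattice paths and found their number to be a polynomial in $q-1$. The groups counted by $f(n,p)$ are those for which every irreducible character is Heisenberg. For these, the expected form of polynomiality is the following.

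\begin{definition}
A function of a prime $p$ is \emph{PORC} if there is a modulus $N$ such that, for large $p$, the function agrees with a polynomial on each residue class modulo $N$. It is \emph{polynomial on Frobenius sets} if there is a finite Galois extension of $\QQ$ such that, for large $p$, the function agrees with a polynomial on each set of primes with a given Frobenius class.
\end{definition}

The first notion is the cyclotomic case of the second. Higman conjectured in 1960 that the number of groups of order $p^n$ is PORC, and this has been confirmed for $n\le 7$ \cite{OVL}. His evidence came from class two: he proved that the groups of order $p^n$ whose Frattini subgroup is central and elementary abelian are counted by a PORC function \cite{H2}. Evseev \cite{E} took up the problem for all groups of class two, and extended Higman's theorem to the groups whose Frattini subgroup is central. To our knowledge the question of whether $f(n,p)$ is PORC has remained open. It concerns the main body of finite groups, since by recent work of Li and Qiao \cite{LQ} and of Su and Xia \cite{SX} almost all finite groups are $2$-groups of class two.

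Non-PORC counts are known for special families of higher class. Du Sautoy and Vaughan-Lee \cite{dSVL} found one among the class three descendants of a group of order $p^9$, and du Sautoy and Lee \cite{dSL} found one among the naturally graded two-generator groups of order $p^{13}$. Such examples leave open the possibility that the irregular contributions cancel once every group is counted. Our first result is that irregular contributions occur already in class two and do not cancel.

\begin{theorem}\label{thm1}
There are constants $C$ and $n_0$ with the following property. If $n\geq n_0$, then no function $g$ which is polynomial on Frobenius sets satisfies
\[ f(n,p)=g(p)+O\bigl(p^{\frac{2}{27}n^3-Cn^2}\bigr)\qquad\text{as }p\to\infty.\]
In particular, $f(n,p)$ is not PORC for any $n\geq n_0$.
\end{theorem}

For comparison, $f(n,p)$ has order of magnitude $p^{\frac{2}{27}n^3+O(n^2)}$ \cite{H1}. The same proof shows that no restricted class of formulas can describe these numbers, because they contain the arithmetic of every variety.

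\begin{theorem}\label{thm2}
Let $Y$ be a scheme of finite type over $\ZZ$, let $\mathcal{N}$ be an infinite set of positive integers, and let $k\geq1$. There are $n_1,\dots,n_r\in\mathcal{N}$, PORC functions $c_1,\dots,c_r$, and an integer $e$ such that
\[ |Y(\FF_p)|=p^{-e}\sum_{i=1}^r c_i(p)f(n_i,p)+O(p^{-k})\qquad\text{as }p\to\infty.\]
\end{theorem}

This statement is modeled on the universality theorem of Belkale and Brosnan \cite{BB}, and more closely on Rossmann's theorem \cite{R} that class numbers of unipotent groups approximate arbitrary point counts modulo powers of $q$. In those results one is free to choose a graph or a group scheme adapted to $Y$. Here the only parameter is $n$, and the main difficulty is to extract many independent quantities from a single sequence.

We begin as Higman does, by counting groups together with an automorphism. For large $n$ the count is dominated by automorphisms which are nearly scalar. An asymptotic argument then separates the contributions according to the multiplicities of the dominant eigenvalue. These contributions obey an exact formula, which we may continue from large multiplicities down to small ones. Repeating this step lets us prescribe all the eigenvalues. What remains is a count of ideals in $\ZZ_p[[t]]$, in which we locate the points and lines of a plane. The last stage uses two borrowed ideas: interpolation with gadgets, as in counting complexity \cite{DG}, and von Staudt's constructions, as in \cite{BB,Mn}.

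Section \ref{prelim-sect} expresses $f(n,p)$ as a sum over modules and sets up a notion of approximation. Section \ref{lemma-sect} contains three lemmas about this sum. We separate the eigenvalues in Section \ref{eig-sect}, construct the incidence geometry in Section \ref{inc-sect}, and deduce Theorems \ref{thm1} and \ref{thm2} in Section \ref{app-sect}.

\section{Preliminaries}\label{prelim-sect}

Throughout, $p$ is an odd prime, $\NN=\{0,1,2,\dots\}$, and $\GL_d$ abbreviates $\GL_d(\FF_p)$. Constants implied by $O(\cdot)$ never depend on $p$.

\subsection{Modules and configurations}

By a \emph{module} we mean a finite abelian $p$-group $M$ with an automorphism $\sigma$, that is, a finite module over $\ZZ_p[\sigma^{\pm1}]$. Put $\ell(M)=\log_p|M|$. The symbols $\Hom$, $\Ext$, $\Aut$, $\rad$, $\soc$ refer to this ring, while $\otimes$ and $\wedge^2$ are taken over $\ZZ$ with $\sigma$ acting diagonally. We write $M^\vee$ for the Pontryagin dual, with $(\sigma\phi)(m)=\phi(\sigma m)$.

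The simple modules $S_\xi$ are indexed by the monic irreducible polynomials $\xi\neq\sigma$ in $\FF_p[\sigma]$, which we call \emph{points}. We identify the points of degree one with $\FF_p^\times$, and for $\alpha\in\FF_p^\times$ we define $\alpha\xi$ by $S_{\alpha\xi}=S_\alpha\otimes S_\xi$. Every module is the direct sum of its primary components $M_\xi$. If each simple module occurs at most $g$ times in $M/\rad M$ and at most $g'$ times in $\soc N$, then $M$ has $g$ generators and $N^\vee$ has $g'$ generators, so
\begin{equation}\label{hom-bound}
|\Hom(M,N)|\le\min\bigl(|N|^g,|M|^{g'}\bigr).
\end{equation}

The local rings of $\ZZ_p[\sigma^{\pm1}]$ at the points are regular of dimension two. Hence the alternating sum of the numbers $\ell(\Ext^i(M,N))$ is zero, and $\Ext^2(M,N)\cong M^\vee\otimes_{\ZZ_p[\sigma^{\pm1}]}N$ is dual to $\Hom(N,M)$ by local duality \cite[Chapter 3]{BH}. Consequently, the sum of $1/|\Aut(L\supset L')|$ over the isomorphism classes of pairs of modules with $L'\cong N$ and $L/L'\cong M$ is
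\begin{equation}\label{ext}
\frac{|\Ext^1(M,N)|}{|\Hom(M,N)|\,|\Aut M|\,|\Aut N|}=\frac{|\Hom(N,M)|}{|\Aut M|\,|\Aut N|}.
\end{equation}
The left side is the usual orbit count for extensions (Riedtmann's formula).

Write $\mu(M/M')$ for the M\"obius function of the interval $[M',M]$ in a lattice of submodules. It vanishes unless $M/M'$ is semisimple, is multiplicative over primary components, and has $\mu(S_\xi^j)=(-1)^jq^{\binom j2}$ for $q=p^{\deg\xi}$.

\begin{definition}
A \emph{configuration} is a triple of modules $x=(A,B',B)$ with $B'\subset B$, taken up to isomorphism. Its \emph{size} is $\ell(A)+\ell(B)$ and its \emph{weight} is
\[ \wt(x)=\frac{\mu(B/B')\,|\Hom(\wedge^2A,B')|\,|\Hom(B,A)|}{|\Aut A|\,|\Aut(B\supset B')|}.\]
Its \emph{profile} is the pair of semisimple modules $V=(A/\rad A)\oplus S_1$ and $W=\soc B'$. We write $d_\xi$ and $w_\xi$ for the multiplicities of $S_\xi$ in $V$ and $W$.
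\end{definition}

The extra summand $S_1$ accounts for multiplication by $p$. Note that $d_1\geq1$, and that $\ell(V)+\ell(W)$ exceeds the size by at most one.

\begin{proposition}\label{config-prop}
The number $f(n,p)$ is the sum of the weights of the configurations of size $n$.
\end{proposition}

\begin{proof}
By Baer's correspondence \cite{Baer}, $f(n,p)$ is the number of Lie rings $L$ of order $p^n$ with $[L,[L,L]]=0$. The class equation of $\Aut L$ shows that this is the sum of $1/|\Aut(L,\sigma)|$ over the isomorphism classes of pairs $(L,\sigma)$ with $\sigma\in\Aut L$. Such a pair amounts to a module $L$, a submodule $B=[L,L]$, and a surjective homomorphism $\wedge^2A\to B$, where $A=L/B$. There are $\sum_{B'\subset B}\mu(B/B')|\Hom(\wedge^2A,B')|$ such surjections, so the result follows from (\ref{ext}).
\end{proof}

\subsection{Approximating functions of $p$}

Let $\cF$ be the ring of rational-valued functions of $p$ which are $O(p^t)$ for some $t$, two functions being identified if they agree for large $p$. Let $\cP\subset\cF$ be the subring of functions given by an element of $\QQ(p)$ on each residue class to some modulus. Fix a $\cP$-submodule $\cT_0\subset\cF$, to be chosen in Section \ref{app-sect}, and define
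\[ \nu(g)=\inf\{t : g=h+O(p^t)\text{ for some }h\in\cT_0\}\qquad\text{and}\qquad \cT=\{g\in\cF:\nu(g)=-\infty\}.\]
Then $\cT$ is a $\cP$-module and $\nu$ descends to $\cF/\cT$. We have $\nu(g+g')\le\max(\nu(g),\nu(g'))$, with equality when $\nu(g)\neq\nu(g')$. Also $\nu(cg)=\deg c+\nu(g)$ for nonzero $c\in\QQ(p)$.

An \emph{exponential sum} in $y\in\NN^t$ is a finite sum $\sum_ic_ip^{P_i(y)}$, where $c_i\in\cF$ and the $P_i$ are integer-valued polynomials not depending on $p$. After collecting terms we may assume that the differences $P_i-P_j$ are nonconstant.

\begin{lemma}\label{sep-lem}
If an exponential sum lies in $\cT$ whenever all coordinates of $y$ are large, then each collected coefficient $c_i$ lies in $\cT$. In particular, the sum lies in $\cT$ for all $y\in\NN^t$.
\end{lemma}

\begin{proof}
Choose $y_0$ with positive coordinates such that the numbers $P_i(y_0)-P_i(0)$ are distinct. If $y$ is a large multiple of $y_0$, then the numbers $P_i(y)+\nu(c_i)$ with $c_i\notin\cT$ are distinct. If there are any such $i$, the largest of these numbers is the value of $\nu$ on the sum, so the sum is not in $\cT$.
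\end{proof}

\section{Constructions and lemmas}\label{lemma-sect}

Our first lemma describes how weights depend on the multiplicities in the profile. It is essential that the formula holds for all multiplicities, including small ones.

\begin{lemma}\label{exact-lem}
Fix an integer $r\geq-1$ and a finite set $\Sigma$ of points containing $1$. For $d,w\in\NN^\Sigma$ let $V=\bigoplus S_\xi^{d_\xi}$ and $W=\bigoplus S_\xi^{w_\xi}$. The total weight of the configurations with profile $(V,W)$ and size $\ell(V)+\ell(W)+r$ is
\[ \frac{|\Hom(\wedge^2V,W)|}{|\Aut V|\,|\Aut W|}\,L,\]
where $L$ is a Laurent polynomial in the variables $p^{d_\xi}$ and $p^{w_\xi}$. The exponents of $L$ are at most $C$ in absolute value and its coefficients are $O(p^C)$, where $C$ and the implied constant depend only on $r$ and $\sum_{\xi\in\Sigma}\deg\xi$.
\end{lemma}

\begin{proof}
By the Krull--Schmidt theorem, a configuration is uniquely of the form
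\[x=(A_0\oplus E,\ B_0'\oplus F,\ B_0\oplus F),\]
where $E=\bigoplus S_\xi^{e_\xi}$ and $F=\bigoplus S_\xi^{f_\xi}$ are semisimple, $A_0$ has no simple summand, and the pair $B_0\supset B_0'$ has no summand $S_\xi\supset S_\xi$. Let $(V_0,W_0)$ be the profile of the \emph{core} $x_0=(A_0,B_0',B_0)$. Then $V=V_0\oplus E$ and $W=W_0\oplus F$, and $r+1=\ell(\rad A_0)+\ell(B_0/W_0)$.

The conditions on the core give $\soc A_0\subset\rad A_0$ and $W_0\subset\rad B_0$. The maximal ideal at each point has two generators, so $A_0/\soc A_0$ embeds in $(\rad A_0)^2$, and $\rad B_0$ is a quotient of $(B_0/W_0)^2$. Therefore
\begin{equation}\label{core-bound}
\ell(A_0)\le3\ell(\rad A_0)\qquad\text{and}\qquad\ell(B_0)\le3\ell(B_0/W_0).
\end{equation}
Thus the cores have bounded size, and both their number and their weights are bounded by a fixed power of $p$.

If $M$ and $N$ have no common summand, then $\Aut(M\oplus N)$ has order $|\Aut M||\Aut N|$ times $|\Hom(M,N)||\Hom(N,M)|$, and likewise for pairs of modules. Hence the quantity $|\Aut E||\Aut F|\wt(x)$ is $\wt(x_0)$ multiplied by
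\begin{equation}\label{ratio}
\frac{|\Hom(\wedge^2E\oplus(E\otimes A_0),B_0'\oplus F)|\,|\Hom(\wedge^2A_0,F)|\,|\Hom(F,A_0\oplus E)|\,|\Hom(B_0,E)|}{|\Hom(A_0,E)|\,|\Hom(E,A_0)|\,|\Hom(B_0,F)|\,|\Hom(F,B_0')|}.
\end{equation}
Tensor products of semisimple modules are semisimple. So the factors of (\ref{ratio}) whose logarithms are not linear in $e$ and $f$ are
\[ |\Hom(\wedge^2E,B_0'\oplus F)|=|\Hom(\wedge^2E,W)|,\qquad |\Hom(E\otimes A_0,F)|\,|\Hom(F,E)|=|\Hom(E\otimes V_0,F)|.\]
It follows that (\ref{ratio}) is $|\Hom(\wedge^2V,W)|\,p^{\lambda(d,w)}$, where $\lambda$ is an affine function with bounded integer coefficients depending on the core. Finally, for $d\geq a$ we have
\begin{equation}\label{gl}
\frac{1}{|\GL_{d-a}(\FF_q)|}=\frac{q^{a(d-a)}\prod_{i<a}(q^d-q^i)}{|\GL_d(\FF_q)|},
\end{equation}
and the right side vanishes for $0\le d<a$. Apply this to each factor of $\Aut E$ and $\Aut F$, and sum over the cores whose profiles are supported in $\Sigma$.
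\end{proof}

Let $G(n,d,w)$ be the sum of $\wt(x)$ over the pairs $(x,\alpha)$ in which $x$ has size $n$, $\alpha\in\FF_p^\times$, $d_\alpha=d$, and $w_{\alpha^2}=w$. This vanishes unless $m=n-d-w\geq-1$. For such a pair,
\[\log_p|\Hom(\wedge^2V,W)|=w\tbinom d2+(\text{an affine function of $d$ and $w$}),\]
where the affine function is determined by the rest of the profile, which has $\ell\le m+1$. Summing Lemma \ref{exact-lem} over $\alpha$ and the rest of the profile gives
\begin{equation}\label{one-mark}
G(m+d+w,d,w)=\frac{p^{w\binom d2}}{|\GL_d|\,|\GL_w|}\,C_m(p^d,p^w)\qquad\text{for all }d,w\in\NN,
\end{equation}
where $C_m(u,v)$ is a Laurent polynomial with coefficients in $\cF$. The next lemma says that bounded values of $m$ account for nearly all of $f(n,p)$.

\begin{lemma}\label{dom-lem}
Fix $D$. If $M$ is large enough, then for all large $n$ we have
\[ f(n,p)=\sum_{d+w\geq n-M}G(n,d,w)+O\bigl(p^{\frac2{27}n^3-Dn^2}\bigr)\qquad\text{as }p\to\infty.\]
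\end{lemma}

\begin{proof}
Put $H=\log_p|\Hom(\wedge^2A,B')|$. There are $O(p^{2n^2})$ configurations of size $n$. Each has $|\wt(x)|\le p^{H+n^2}$, and each is counted fewer than $p$ times in the sum. So it suffices to show that a configuration with $H\geq\frac2{27}n^3-(D+4)n^2$ is counted exactly once.

Let $a=\ell(A)$ and $b=n-a$. Let $g$ and $g'$ be the largest multiplicities in $A/\rad A$ and in $W$. Write $A/pA$ as a sum of cyclic modules $A_1,\dots,A_g$. Then $A_i\otimes A_j$ is generated by $\min(\dim A_i,\dim A_j)$ elements. By Nakayama's lemma, $\wedge^2A$ is therefore generated by at most $\sum_{i\le j}\frac12(\dim A_i+\dim A_j)\le\frac12a(g+1)$ elements. Since also $\ell(\wedge^2A)\le\frac12a^2$, we get from (\ref{hom-bound}) that
\[ H\le\tfrac12a(g+1)b\qquad\text{and}\qquad H\le\tfrac12a^2g'\le\tfrac12a^2b\le\tfrac2{27}n^3.\]
For large $n$, our assumption on $H$ forces $a>0.6n$ and $b>0.3n$. It then forces $a-g$ and $b-g'$ to be at most $M/2$, provided $M$ is large in terms of $D$. Hence the multiplicities $g$ and $g'$ are attained at points $\alpha$ and $\beta$ of degree one.

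If $\beta\neq\alpha^2$, then $\ell((\wedge^2A)_\beta)\le aM$ and $\ell(B'/B'_\beta)\le M$, so $H=O(n^2)$, a contradiction. Thus $d_\alpha+w_{\alpha^2}\geq n-M$. Any other $\alpha'\in\FF_p^\times$ has $d_{\alpha'}+w_{\alpha'^2}\le n+1-d_\alpha<n/2$.
\end{proof}

Our third lemma rules out cancellation among the terms with a given value of $m$.

\begin{lemma}\label{theta-lem}
Let $C(u,v)$ be a nonzero Laurent polynomial with coefficients in $\cF/\cT$. As $n\to\infty$,
\[ \nu\left(\sum_{d+w=n}\frac{p^{w\binom d2}}{|\GL_d|\,|\GL_w|}\,C(p^d,p^w)\right)=\tfrac2{27}n^3-\tfrac23n^2+O(n).\]
\end{lemma}

\begin{proof}
Write $n=3y+\epsilon$ with $\epsilon\in\{0,1,2\}$ fixed, and put $d=2y+j$ and $w=y+\epsilon-j$. For $j=0$ the fraction in the sum has degree $\frac2{27}n^3-\frac23n^2+O(n)$ in $p$. Dividing the $j$th summand by this fraction gives the value at $X=p^y$ of
\[ T_j(X)=X^{-a(j)}p^{b(j)}\rho_j(X)\,C(p^jX^2,p^{\epsilon-j}X),\]
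where $a(j)=\frac32j(j+1)-2\epsilon j$ and $b(j)=-\frac12j^2(j+3)+\epsilon\binom j2+2\epsilon j$, and where for $j\geq0$
\[ \rho_j(X)=\prod_{i=1}^j\frac{1-p^{i-1-\epsilon}X^{-1}}{1-p^{-i}X^{-2}}\qquad\text{and}\qquad\rho_{-j}(X)=\prod_{i=1}^{j}\frac{1-p^{i-1}X^{-2}}{1-p^{-i-\epsilon}X^{-1}}.\]
We must show that $\nu(\sum_jT_j(p^y))=O(y)$, the sum being over $-2y\le j\le y+\epsilon$.

Expand each $T_j$ as a Laurent series in $X^{-1}$. Let $\kappa$ be the largest value of $2\gamma+\beta$ over the monomials $u^\gamma v^\beta$ of $C$. Then $T_j$ has degree at most $\kappa-a(j)$, so $T=\sum_{j\in\ZZ}T_j$ is a well-defined formal series. We claim that $T\neq0$.

The series $\rho_j$ has constant term $1$, and its coefficients have degree at most $j^2/2$ in $p$. So every coefficient of $T_j$ has $\nu\le b(j)+\frac12j^2+O(|j|+1)$. Now take $J$ large, and consider the coefficient of $X^{\kappa-a(-J)}$ in $T$.
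\begin{enumerate}
\item[(1)] The terms with $j<-J$ do not contribute, as $a(j)>a(-J)$.
\item[(2)] The term $j=-J$ contributes an element with $\nu=b(-J)+O(J)$. This is because the monomials of $C$ with $2\gamma+\beta=\kappa$ have distinct values of $\gamma-\beta$, so one of them dominates.
\item[(3)] The terms with $j>-J$ contribute elements with $\nu\le b(-J)-J^2+O(J)$. Indeed, our bound on their coefficients is largest at $j=-J+1$, and $b(-J+1)=b(-J)-\frac32J^2+O(J)$.
\end{enumerate}
This proves the claim. Let $cX^K$ be the leading term of $T$.

For $-2y\le j\le y+\epsilon$ and $y\geq1$ we have
\[ -ya(j)+b(j)=-\tfrac12j^2(3y+j+3-\epsilon)+O(y|j|)\le-\tfrac12yj^2+O(y|j|).\]
Moreover $\rho_j(p^y)$ has degree zero in $p$, and $\nu(C(p^d,p^w))\le O(y)$. So we may fix $J'$ such that whenever $|j|>J'$, the series $T_j$ has degree less than $K$ and $\nu(T_j(p^y))\le(K-1)y$. The sum of the $T_j$ with $|j|\le J'$ is a Laurent polynomial with leading term $cX^K$, divided by a polynomial in $X^{-1}$ over $\QQ(p)$ with constant term $1$. Its value at $p^y$ therefore has $\nu=Ky+\nu(c)$ for large $y$, and so does the whole sum.
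\end{proof}

\section{Eigenvalues and networks}\label{eig-sect}

In this section and the next we assume that $\cT_0$ has the following property:
\begin{equation}\label{hyp}
\text{For every $C$ there are infinitely many $n$ with }\nu(f(n,p))\le\tfrac2{27}n^3-Cn^2.
\end{equation}
Our aim is to show that more and more refined counts lie in $\cT$.

\begin{proposition}\label{one-prop}
For all $n,d,w$ we have $G(n,d,w)\in\cT$.
\end{proposition}

\begin{proof}
Otherwise, let $m$ be least such that the polynomial $C_m$ in (\ref{one-mark}) is nonzero modulo $\cT$. Apply Lemma \ref{dom-lem} with $D>m+2$ and $M\geq m$, and apply Lemma \ref{theta-lem} to each of $C_m,\dots,C_M$ that is nonzero modulo $\cT$. The terms coming from $C_m$ dominate, so
\[\nu(f(n,p))=\tfrac2{27}n^3-\bigl(\tfrac29m+\tfrac23\bigr)n^2+O(n).\]
This contradicts (\ref{hyp}).
\end{proof}

We now take $w=0$ and use the remaining parameter $d$ to detect the other eigenvalues.

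\begin{definition}
Let $k\geq1$. A \emph{marking} is a list $\bm$ of triples $(k_i,s_i,s_i')\in\NN^3$, for $1\le i\le N$, with $1\le k_i\le k$. Let $G_k(n,d,\bm)$ be the sum of $\wt(x)$ over the tuples $(x,\alpha,\xi_1,\dots,\xi_N)$ such that:
\begin{enumerate}
\item[(i)] $x$ has size $n$, and $\alpha\in\FF_p^\times$ has $d_\alpha=d$ and $w_{\alpha^2}=0$;
\item[(ii)] $\alpha,\xi_1,\dots,\xi_N$ are distinct points, with $\deg\xi_i=k_i$ and $(d_{\xi_i},w_{\alpha\xi_i})=(s_i,s_i')$;
\item[(iii)] $d_\xi=w_{\alpha\xi}=0$ for every other point $\xi$ of degree less than $k$.
\end{enumerate}
Let $G_k^*(n,d,\bm)$ be the sum of the $2^N$ versions of $G_k(n,d,\bm)$ obtained by interchanging $s_i$ and $s_i'$ for some set of indices $i$.
\end{definition}

\begin{proposition}\label{many-prop}
For all $k,n,d,\bm$ we have $G^*_k(n,d,\bm)\in\cT$.
\end{proposition}

\begin{proof}
The case where $k=1$ and $\bm$ is empty is Proposition \ref{one-prop}. If the result holds for $k$ and all markings, then it holds for $k+1$ and all markings with every $k_i\le k$. This follows by inclusion--exclusion over the further points $\xi$ of degree $k$ with $(d_\xi,w_{\alpha\xi})\neq(0,0)$, of which there are at most $n+1$.

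It therefore suffices to fix $k$ and $\bm$, assume that $G_k^*(n,d,\bm)\in\cT$ for all $n$ and $d$, and prove the same after appending a triple $(k,s,s')$ to $\bm$. In what follows, a \emph{tuple} is one of those counted in $G_k^*(n,d,\bm)$ for some $n$ and $d$, with its multiplicity. Put $m=n-d$.

\medskip\noindent\emph{Step 1: dependence on $d$.}
Call a tuple \emph{reduced} if $A$ has no summand $S_\alpha$. Every tuple arises from a unique reduced tuple $\tau$, with the same value of $m$, by adding copies of $S_\alpha$ to $A$. As in (\ref{core-bound}), $\tau$ has size $O(m)$. Formula (\ref{ratio}) applies with $F=0$ and $E=S_\alpha^e$, and $\Hom(\wedge^2E,B')=0$ because $w_{\alpha^2}=0$. Together with (\ref{gl}), it shows that the tuple with $d_\alpha=d$ has weight $L_\tau(p^d)/|\GL_d|$. Here $L_\tau(u)$ is a Laurent polynomial whose exponents differ by $O(m)$ from
\[ \gamma(\tau)=\log_p|\Hom(S_\alpha\otimes A,B')|,\qquad\text{computed for $\tau$.}\]
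Let $L_m$ be the sum of the $L_\tau$ with a given value of $m$. By hypothesis and Lemma \ref{sep-lem}, the coefficients of $L_m$ lie in $\cT$.

For $r\geq-1$ and $s,s'\in\NN$, let $L_{r,s,s'}$ be the sum of $L_\tau$ over the pairs $(\tau,\xi)$ in which $\tau$ has $m=r+k(s+s')$, and $\xi$ is a further point of degree $k$ with $(d_\xi,w_{\alpha\xi})=(s,s')$. We must show that $L_{r,s,s'}+L_{r,s',s}$ has coefficients in $\cT$.

For fixed $r$, the part of the profile not specified by $d,s,s'$ has bounded size. Given that part, the terms of $\log_p|\Hom(\wedge^2V,W)|$ which involve $d$ are $d(kss'+c)$ for a constant $c$. So Lemma \ref{exact-lem} yields
\[ L_{r,s,s'}(u)=\frac{u^{kss'}}{|\GL_s(\FF_{p^k})|\,|\GL_{s'}(\FF_{p^k})|}\sum_\delta u^\delta H_{r,\delta}(s,s')\qquad\text{for all }s,s'\in\NN,\]
where $\delta$ runs over a finite set of integers depending on $r$, and each $H_{r,\delta}$ is an exponential sum.

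\medskip\noindent\emph{Step 2: the highest exponents.}
We claim that for each $C$ there is an $M$ such that, if $m$ is large and $\Gamma\geq m^2/(4k)-Cm$, then the coefficients of $u^\Gamma$ satisfy
\begin{equation}\label{top}
[u^\Gamma]L_m=\sum_{r=-1}^M\ \sum_{k(s+s')=m-r}[u^\Gamma]L_{r,s,s'}.
\end{equation}
Suppose $[u^\Gamma]L_\tau\neq0$, so that $\gamma(\tau)\geq m^2/(4k)-O(m)$. Put $a_\xi=\ell(A_\xi)$ and $b_\xi=\ell(B'_{\alpha\xi})$. By (\ref{hom-bound}), a point $\xi$ contributes to $\gamma(\tau)$ at most
\[ \min(d_\xi b_\xi,\ w_{\alpha\xi}a_\xi)\le\tfrac14(a_\xi+b_\xi)(d_\xi+w_{\alpha\xi}).\]
The points $\alpha,\xi_1,\dots,\xi_N$ contribute $O(m)$, as $w_{\alpha\xi}$ is bounded for them. Over the other points, the sum of $a_\xi+b_\xi$ is at most $m+1$. Hence one of these other points has $d_\xi+w_{\alpha\xi}\geq m/k-O(1)$, and its degree is at least $k$ by (iii). But $\sum_{\xi\neq\alpha}(d_\xi+w_{\alpha\xi})\deg\xi\le m+1$. So for large $m$ this point is unique and has degree exactly $k$. Thus $\tau$ is counted exactly once on the right side of (\ref{top}) if $M$ is large, which proves the claim.

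\medskip\noindent\emph{Step 3: separation.}
We show by induction on $r$ that $H_{r,\delta}(s,s')+H_{r,\delta}(s',s)\in\cT$ for all $\delta,s,s'$. Fix $r$, $\delta$, and a large integer $j$. Let $s=s'+j$ with $s'\to\infty$, and apply (\ref{top}), with $M\geq r$, to
\[ m=r+k(s+s')\qquad\text{and}\qquad\Gamma=kss'+\delta=\frac{(m-r)^2}{4k}-\frac{kj^2}4+\delta.\]
Consider the terms $[u^\Gamma]L_{r',t,t'}$ on the right side. Those with $r'<r$ have sum in $\cT$ by induction. Those with $r'>r$ vanish, because $L_{r',t,t'}$ has degree at most $(m-r')^2/(4k)+O(1)<\Gamma$. A nonzero term with $r'=r$ has $(t-t')^2-j^2$ bounded independently of $j$. As $j$ is large, this forces $\{t,t'\}=\{s,s'\}$.

Therefore $H_{r,\delta}(s'+j,s')+H_{r,\delta}(s',s'+j)\in\cT$ for large $s'$. By Lemma \ref{sep-lem} this holds for every $s'\in\NN$. Fixing $s'$ and applying Lemma \ref{sep-lem} to the variable $j$, we find that it holds for every $j\in\NN$ as well.
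\end{proof}

To use this result we introduce some notation. Let $\Lambda=\ZZ_p[[t]]$, with $\sigma=1+t$ and maximal ideal $\fm=(p,t)$. Let $\cI$ be the set of proper ideals of finite index in $\Lambda$. For $I\in\cI$ put $\ell(I)=\ell(\Lambda/I)$ and $s(I)=\dim\soc(\Lambda/I)$, and define
\[ \sm(I)=\frac{z^{\ell(I)}}{p^{\ell(I)-1}(p-1)}\prod_{i=0}^{s(I)-1}(1-p^iz)\in\QQ[z].\]
The denominator is $|\Aut(\Lambda/I)|$.

\begin{definition}
A \emph{network} is a finite set of vertices, divided into \emph{sources} and \emph{targets}, with a set of \emph{triangles}, each consisting of two distinct sources and a target. We require that there be an integer-valued function $\deg$ on the vertices, injective on sources and on targets, with the following property. For any sources $u,u'$, possibly equal, and any target $v$, we have $\deg u+\deg u'=\deg v$ if and only if $\{u,u',v\}$ is a triangle. The \emph{series} of the network is
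\[ Z=\sum\ \prod_v\sm(I_v)\prod_{\{u,u',v\}}\bigl|\Hom\bigl(\Lambda/I_u\otimes\Lambda/I_{u'},\,(\Lambda/I_v)^\vee\bigr)\bigr|\in\QQ[[z]].\]
The sum is over all assignments of an ideal $I_v\in\cI$ to each vertex, and the two products are over vertices and over triangles.
\end{definition}

\begin{theorem}\label{net-thm}
The coefficients of the series of any network lie in $\cT$.
\end{theorem}

\begin{proof}
Adding a large constant to the degrees of the sources, and twice that constant to the degrees of the targets, we may assume that all the degrees are distinct elements of $\{1,\dots,N\}$ with $N\geq2$. Use markings with $N$ triples $(1,s_a,s_a')$, and take $k>n+1$, so that condition (iii) applies to every unmarked point.

\medskip\noindent\emph{Step 1: prescribing multiplicative relations.}
Fix $d$ and $n-\sum_a(s_a+s_a')$. By Lemma \ref{exact-lem}, the product of $G_k$ with $\prod_a|\GL_{s_a}||\GL_{s_a'}|$ is an exponential sum in $s$ and $s'$. The exponents coming from a given $(\alpha,\xi_1,\dots,\xi_N)$ have cubic part $\frac12\sum s_as_bs_c'$, summed over the triples $(a,b,c)$ with $\xi_a\xi_b=\alpha\xi_c$. For $G_k^*$ we must allow each $s_a$ to be interchanged with $s_a'$. By Proposition \ref{many-prop} and Lemma \ref{sep-lem}, the part of $G_k^*$ with cubic exponent
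\[ \tfrac12\sum_{a+b=c}s_as_bs_c'\]
lies in $\cT$.

No interchange occurs in this part. Indeed, each cubic monomial has two factors which are multiplicities in $V$ and one which is a multiplicity in $W$. The monomial $s_1^2s_2'$ thus shows that the indices $1$ and $2$ are not interchanged, and $s_1s_{c-1}s_c'$ then shows the same for each $c$ by induction. It follows that this part is the subsum of $G_k$ in which $\xi_a=\alpha g^a$ for some $g\in\FF_p^\times$ of order at least $2N$.

Now set $(s_a,s_a')=(1,0)$ if $a$ is the degree of a source, $(0,1)$ if $a$ is the degree of a target, and $(0,0)$ otherwise. Let $\mathcal{G}_d$ be the generating series, with $z$ recording $n$, of the subsums just described. Its coefficients lie in $\cT$.

\medskip\noindent\emph{Step 2: summing over $B$.}
Apart from the factor $|\Hom(\wedge^2A,B')|$, the term $\wt(x)z^n$ is a product of local factors, one for each point. For a point $\xi$ let
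\[ e_\xi(z)=\sum_{j\geq0}\frac{\mu(S_\xi^j)}{|\Aut S_\xi^j|}z^{j\deg\xi}.\]
This is the local factor summed over $B_\xi$ when $A_\xi=B_\xi'=0$. The product $e(z)=\prod_\xi e_\xi(z)$ lies in $1+z\,\QQ(p)[[z]]$, since the number of points of each degree is a polynomial in $p$.

Suppose $\deg\xi=1$. Then $e_\xi(pz)=(1-z)e_\xi(z)$. Multiplying $\sigma$ by a Teichm\"uller representative identifies the $\xi$-primary modules with the finite $\Lambda$-modules, compatibly with tensor products. If $A_\xi=\Lambda/I$ and $B'_\xi=0$, then the local factor summed over $B_\xi$ is
\[ \frac{z^{\ell(I)}e_\xi(p^{s(I)}z)}{|\Aut(\Lambda/I)|}=\sm(I)e_\xi(z).\]
By (\ref{ext}) we obtain the same answer if $A_\xi=0$ and $B_\xi'=(\Lambda/I)^\vee$. Hence the terms of $\mathcal{G}_1$ with $\alpha=1$, which have $A_1=B_1'=0$, sum to $c(p)e(z)Z$. Here $c(p)$ is the number of elements of $\FF_p^\times$ of order at least $2N$, which is a unit of $\cP$.

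\medskip\noindent\emph{Step 3: removing the terms with $\alpha\neq1$.}
Since $d_1\geq1$, all terms of $\mathcal{G}_0$ have $\alpha\neq1$. In a term of $\mathcal{G}_0$ or $\mathcal{G}_1$ with $\alpha\neq1$, the point $1$ must be some $\xi_a$ with $s_a=1$. Then $s_a'=0$, so $B'_\alpha=0$. Also $\Hom(A_\alpha\otimes A,B')=0$, because $w_{\alpha^2}=0$ and $s_bs_b'=0$ for all $b$. The component $A_\alpha$ therefore affects only the local factor at $\alpha$, and we conclude that
\[ \mathcal{G}_1=c(p)e(z)Z+\mathcal{G}_0\sum_{I\in\cI}\sm(I).\]

It remains to check that the last sum lies in $\QQ(p)[[z]]$. An ideal $I$ of finite index has $\dim I/\fm I=s(I)+1$, by a minimal free resolution of $\Lambda/I$. Summing over all such ideals, including $\Lambda$, we get
\[ \sum_Iy^{\ell(I)}\prod_{i=0}^{s(I)}(1-p^iy)=\sum_{I'\subset I}\mu(I/I')\,y^{\ell(I')}=1.\]
Setting $y=z/p$ gives $\sum_{I\in\cI}\sm(I)=z/((p-1)(1-z/p))$. We can now solve for $Z$.
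\end{proof}

\section{Counting ideals and incidences}\label{inc-sect}

In this section we build networks whose series count configurations of points and lines. We need only two ways of making networks.

\begin{lemma}\label{real-lem}
\begin{enumerate}
\item[(1)] Given a finite simple bipartite graph between sources and targets, we obtain a network by completing each edge to a triangle with a new source.
\item[(2)] A network remains a network if we add an isolated vertex, or if we add a triangle with one old vertex and two new ones.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), give the vertices of the graph generic integer degrees, and give the new source on the edge $uv$ the degree $\deg v-\deg u$. For (2), let $y$ be very large. An isolated vertex gets degree $y$. If the old vertex is a source $u$, the new source and target get degrees $y$ and $y+\deg u$. If it is a target $v$, the new sources get degrees $y$ and $\deg v-y$.
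\end{proof}

A \emph{pendant} is a network built from a single \emph{root} vertex by the moves in (2). Its \emph{value} is the function of $I\in\cI$ obtained from its series by fixing the ideal $I$ at the root and omitting the factor $\sm(I)$.

\begin{definition}
Let $F:\cI\to\QQ((z))$ be a function defined for each large $p$. We say that $F$ is \emph{admissible for sources} if, for every $M$, some $\QQ(p)[z^{\pm1}]$-linear combination of values of pendants rooted at a source agrees with $F$ modulo $z^M$, for all large $p$ and all $I$. Admissibility for targets is defined similarly. A condition on $I$ is admissible if its indicator function is.
\end{definition}

Pendants may be attached at any vertex. It follows that the admissible functions of either kind form an algebra, and that we obtain an admissible function if we weight the vertices of a pendant by admissible functions. Likewise, Theorem \ref{net-thm} remains true when the vertices of a network are weighted by admissible functions.

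\begin{lemma}\label{lift-lem}
If $F$ is admissible and $F=\chi+O(z)$, where $\chi$ takes values in $\{0,1\}$, then $\chi$ is admissible.
\end{lemma}

\begin{proof}
If $F=\chi+O(z^M)$ then $3F^2-2F^3=\chi+O(z^{2M})$. Now iterate.
\end{proof}

Each $I\in\cI$ has
\[ I+(p^2)=(t^k-ph,\ pt^j,\ p^2)\]
for unique integers $k\geq1$ and $0\le j\le k$ and a unique $h\in\FF_p[t]/(t^j)$. Here $k=\ell(I+(p))$ and $k+j=\ell(I+(p^2))$, and every triple $(k,j,h)$ occurs. Write $k(I)$ and $j(I)$ for these integers, and put $\rho(I)=\min(j,\ord_th)$.

\begin{lemma}\label{base-lem}
The condition $k(I)=1$ is admissible for sources.
\end{lemma}

\begin{proof}
Attaching either a triangle or two isolated vertices shows that the function
\[ \sum_{I',I''}\sm(I')\sm(I'')\Bigl(\bigl|\Hom(\Lambda/I\otimes\Lambda/I',(\Lambda/I'')^\vee)\bigr|-p\Bigr)\]
is admissible. If one of $I',I''$ is $\fm$ and the other is $J$, then the $\Hom$ group has order $p^{\min(k(I),k(J))}$. So the only nonzero terms with $\ell(I')+\ell(I'')\le3$ have $J=(p,t^2)$ and $k(I)\geq2$. The function is thus $\frac{2z^3}{p-1}(\chi+O(z))$, where $\chi$ is the indicator of $k(I)\geq2$. Apply Lemma \ref{lift-lem}.
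\end{proof}

The cyclic modules with $k=1$ are the groups $\ZZ/p^i$ on which $\sigma$ acts as some $c\equiv1\pmod p$. There are $p^{i-1}$ of these for each $i\geq1$. Tensoring $\Lambda/I$ with one of them gives $\Lambda/(I^c+(p^i))$, where $I^c$ is the image of $I$ under the substitution $\sigma\mapsto c^{-1}\sigma$. Define
\[ \omega_i(I,I')=\text{the average over $c$ of }\bigl|\Lambda/(I^c+I'+(p^i))\bigr|.\]
This is symmetric in $I$ and $I'$. If either ideal contains $p^i$, then $\omega_{i'}=\omega_i$ for all $i'\geq i$.

Consider a triangle with $I$ at one source and $I'$ at the target, and impose $k=1$ at the other source. Summing over the ideal at that source gives $\frac{1-z}{p-1}\sum_{i\geq1}z^i\omega_i$. Up to the scalar $z/(p-1)$, this equals
\[ \Omega(I,I')=\omega_1+(\omega_2-\omega_1)z+(\omega_3-\omega_2)z^2+\cdots.\]
Consequently, if $F$ is admissible for one kind of vertex, then the constant $\sum_{I'}\sm(I')F(I')$ and the function $\sum_{I'}\sm(I')F(I')\Omega(I,I')$ are admissible for the other kind.

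\begin{lemma}\label{type-lem}
For $K\geq1$ and $0\le r\le K$, each of the following conditions is admissible for both sources and targets:
\begin{enumerate}
\item[(1)] $k(I)=K$;
\item[(2)] $k(I)=K$ and $j(I)\geq r$;
\item[(3)] $k(I)=2K$ and $\rho(I)\geq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we show by induction on $r\geq1$ that $k(I)\geq r$ is admissible for both kinds. Assuming this for $r$, consider the function which is zero unless $k(I)\geq r$, and is otherwise
\[ \sum_{k(I')\geq r}\sm(I')\bigl(\Omega(I,I')-p^r\bigr).\]
It is admissible, and $\omega_1=p^{\min(k(I),k(I'))}$. The only term with $\ell(I')\le r$ has $I'=(p,t^r)$, and it vanishes. Among the terms with $\ell(I')=r+1$, only $I'=(p,t^{r+1})$ can contribute to the coefficient of $z^{r+1}$, and it does so exactly when $k(I)\geq r+1$. Rescaling and applying Lemma \ref{lift-lem} completes the induction.

We prove (2) and (3) together by induction on $r$, the case $r=0$ being (1). Call $I$ \emph{small} if $k(I)=K$ and \emph{large} if $k(I)=2K$. Put $\phi(I)=j(I)$ for small ideals and $\phi(I)=\rho(I)$ for large ones. Suppose $I$ is large and $I'$ is small, with invariants $(j,h)$ and $(j',h')$. Then
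\[ I+I'+(p^2)=\bigl(t^K-ph',\ p(h-t^Kh'),\ pt^j,\ pt^{j'},\ p^2\bigr).\]
We have $j'\le K$, and replacing $I$ by $I^c$ changes $h$ only by a multiple of $t^{2K-1}$. Hence
\[ \omega_1=p^K\qquad\text{and}\qquad\omega_2=p^{K+\min(\phi(I),\phi(I'))}.\]

Now let $r<K$, and let $I$ be either small or large with $\phi(I)\geq r$. Consider
\[ \sum_{I'}\sm(I')\Bigl(z^{-1}\bigl(\Omega-p^K\bigr)+p^K-p^{K+r}\Bigr)=\sum_{I'}\sm(I')\bigl((\omega_2-p^{K+r})+(\omega_3-\omega_2)z+\cdots\bigr),\]
where $I'$ runs over the ideals of the opposite type with $\phi(I')\geq r$. Extended by zero, this is an admissible function of $I$. Let $K'$ be the common value of $k(I')$, so that $\ell(I')\geq K'+r$. If equality holds, then $p^2\in I'$ and $\phi(I')=r$, so the term vanishes.

A term with $\ell(I')=K'+r+1$ contributes to the coefficient of $z^{K'+r+1}$ exactly when $\phi(I')=r+1$ and $\phi(I)\geq r+1$. There are $p^{r+1}$ such ideals $I'$ of small type and one of large type, and in either case they contribute equally. So the sum is $cz^{K'+r+1}(\chi+O(z))$, where $c\in\QQ(p)$ is nonzero and $\chi$ is the indicator of $\phi(I)\geq r+1$. Lemma \ref{lift-lem} again completes the induction.
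\end{proof}

For the rest of this section, a \emph{point} is an element $(a,b)\in\FF_p^2$, and a \emph{line} is a subset of $\FF_p^2$ of the form $y=cx+e$.

\begin{theorem}\label{inc-thm}
Let $\Gamma$ be a finite simple bipartite graph between sources and targets. The number of ways to assign a point to each source and a line to each target, so that adjacent vertices receive an incident point and line, belongs to $\cT$.
\end{theorem}

\begin{proof}
An isolated vertex contributes a factor $p^2$, so we may assume there are none. Let
\[ \ff_4=(t^4,pt^2,p^2)\qquad\text{and}\qquad\ff_5=\fm\ff_4=(t^5,pt^3,p^2t,p^3).\]
These ideals have $\ell=6$ and $\ell=9$. Each substitution $\sigma\mapsto c^{-1}\sigma$ changes $t$ by a multiple of $p$. It therefore preserves both ideals and acts trivially on $\ff_4/\ff_5$.

Form the network in Lemma \ref{real-lem}(1). Using Lemma \ref{type-lem}, impose $k=4$ and $\rho\geq2$ at every vertex of $\Gamma$. Also impose $j=3$ at its sources and $j=2$ at its targets. The ideals $I$ at the sources and $I'$ at the targets then satisfy
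\[ I+(p^2)=(t^4+apt^2,\ pt^3,\ p^2)\ \text{ for some }a\in\FF_p,\qquad\text{and}\qquad I'+(p^2)=\ff_4.\]
On every edge we thus have $\omega_1=p^4$ and $\omega_2=p^6$. Give each edge the factor
\[ z^{-2}\bigl(\Omega-p^4-(p^6-p^4)z\bigr)=(\omega_3-\omega_2)+(\omega_4-\omega_3)z+\cdots.\]
This is a linear combination of $\Omega$ and $1$. So the resulting series is a linear combination of weighted series attached to subgraphs of $\Gamma$, and its coefficients lie in $\cT$.

The edge factor vanishes if $I$ or $I'$ contains $p^2$. Hence only ideals with $\ell(I)\geq8$ and $\ell(I')\geq7$ contribute. We take the coefficient of the lowest possible power of $z$, which comes from the assignments with equality at every vertex. In these, each $I'$ has index $p$ in $\ff_4$ and omits $p^2$, so
\[ I'=(t^4-ep^2,\ pt^2-cp^2)+\ff_5\qquad\text{for a unique }(c,e)\in\FF_p^2.\]
This ideal contains $p^3$ and is fixed by all the substitutions. Thus $\omega_3-\omega_2$ equals $p^7-p^6$ if $I\subset I'$, and is zero otherwise.

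Suppose $I\subset I'$. The quotient $(I+(p^2))/I$ has order $p$ and is generated by $p^2$. So $I$ contains $\fm(I+(p^2))$, and it contains $pt^3-b'p^2$ for some integer $b'$. Since $pt^3\in I'$ and $p^2\notin I'$, the integer $b'$ is divisible by $p$. It follows that $\ff_5\subset I$, and so
\[ I=(t^4+apt^2-bp^2)+\ff_5\qquad\text{for a unique }(a,b)\in\FF_p^2.\]
Conversely, every such ideal is allowed at a source, and it lies in $I'$ exactly when $b=ca+e$. Our coefficient is therefore a nonzero element of $\QQ(p)$ times the required number.
\end{proof}

\section{Applications to the enumeration of groups}\label{app-sect}

We can now pass from incidences to arbitrary equations.

\begin{proposition}\label{scheme-prop}
If $\cT_0$ satisfies (\ref{hyp}), then $|Y(\FF_p)|\in\cT$ for every scheme $Y$ of finite type over $\ZZ$.
\end{proposition}

\begin{proof}
By inclusion--exclusion we may add conditions of non-incidence in Theorem \ref{inc-thm}. By adding auxiliary lines, we may weight an assignment by any power of the number of lines through two given points. This number is $1$ if the points have different abscissae, and is $0$ or $p$ otherwise. Interpolating over $\QQ(p)$, we may therefore require two points to have equal abscissae, or to have different ones. In the same way we may require two lines to have equal slopes. Every count defined by such conditions lies in $\cT$.

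Stratifying $Y$, we may assume that it is affine. After introducing extra variables, we may assume that each of its equations has the form $x_i=0$, $x_i=1$, or $x_i=x_jx_k+x_l$.

Begin with a \emph{frame}: points $O$ and $U$ with different abscissae, and a line $H$ through $O$ which misses $U$. The group of invertible maps $(x,y)\mapsto(\alpha x+\beta,\gamma x+\delta y+\epsilon)$ preserves all our conditions and acts simply transitively on the $p^3(p-1)^2$ frames. So we may take $O=(0,0)$ and $U=(1,1)$, with $H$ the line $y=0$.

Represent the variable $x_i$ by a point $X_i=(x_i,x_i)$ on the line through $O$ and $U$. The equations $x_i=0$ and $x_i=1$ say that $X_i$ has the same abscissa as $O$ or $U$. The point $(x_i,x_j)$ is the unique point which has the abscissa of $X_i$ and lies on the line through $X_j$ with the slope of $H$. We obtain $(0,x_j)$ and $(1,x_j)$ in the same way. The line through $O$ and $(1,x_j)$ has slope $x_j$. The equation $x_i=x_jx_k+x_l$ says that the line of this slope through $(0,x_l)$ contains $(x_k,x_i)$.

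Each auxiliary point and line is uniquely determined by the frame and the $X_i$. Hence $p^3(p-1)^2|Y(\FF_p)|\in\cT$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\cT_0$ be the $\cP$-span of the functions $f(n,p)$ with $n\in\mathcal{N}$. Then (\ref{hyp}) holds trivially. By Proposition \ref{scheme-prop}, $|Y(\FF_p)|$ differs by $O(p^{-k})$ from an element of $\cT_0$. Now expand the coefficients of that element in powers of $p^{-1}$, and truncate them far enough out.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\cT_0$ consist of the functions which, for some finite Galois extension of $\QQ$, are given by an element of $\QQ(p)$ on each Frobenius set. If the theorem fails, then (\ref{hyp}) holds. Apply Proposition \ref{scheme-prop} to the affine curve $Y:y^2=x^3-x$. We find a Galois number field $K$, which we may take to contain $\sqrt{-1}$, and a rational function $g$, such that $|Y(\FF_p)|=g(p)+O(p^{-1})$ for the primes $p$ which split completely in $K$.

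For these primes $|Y(\FF_p)|=p-2a$, where $p=a^2+b^2$ with $a,b\in\ZZ$ \cite[\S18.4]{IR}. Since $|a|\le\sqrt p$, we must have $g(p)=p+c+O(p^{-1})$ for a constant $c$. The integer $a$ is then constant for large $p$. But the primes of the form $a^2+b^2$ with $a$ fixed have density zero, which contradicts Chebotarev's theorem.
\end{proof}

\begin{remarks}
We close with three comments.
\begin{enumerate}
\item[(i)] The groups with central Frattini subgroup, which include the abelian groups, are counted by a PORC function \cite{E}. Theorem \ref{thm1} therefore also holds for the number of groups of class exactly two in which some $p$th power is not central.

\item[(ii)] The irregularity comes from automorphisms rather than from the Jacobi identity, which is vacuous in class two. The ideals in Theorem \ref{inc-thm} describe unipotent automorphisms of abelian groups of exponent $p^3$.

\item[(iii)] The argument gives no explicit value of $n_0$. It also makes no assertion about groups of larger class, or about the total number of irreducible characters of $\mathbf{U}_n(\FF_q)$.
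\end{enumerate}
\end{remarks}

\end{document}
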